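\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gh}{Gh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sing}{Sing}
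\renewcommand{\hat}{\widehat}
\begin{document}

\title{BRST complexes for quantum affine $W$-algebras\\ and their twisted modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a BRST charge for the $W$-algebra attached to any basic Lie
superalgebra, any even nilpotent element and any level. It is built from the
$W$-algebras of levels $k$ and $-k-2h^\vee$ and one pair of ghosts for each
generator, and it defines semi-infinite cohomology in every twisted sector. In
particular, the critical BRST operator of the $W_N$ algebra exists for all $N$.
We prove a vanishing theorem for this cohomology and extend the Feigin--Fuchs
duality of Verma modules to all these $W$-algebras.
\end{abstract}

\section{Introduction}

This paper concerns the vertex algebras $W^k(\fg,f)$ whose structure and
representations were studied by Kac, Roan and Wakimoto \cite{KRW,KW1,KW2}.
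Here $\fg$ is a basic Lie superalgebra, that is, a simple finite-dimensional Lie
superalgebra (possibly a Lie algebra) with reductive even part and a
non-degenerate even supersymmetric invariant form $(\,.\,|\,.\,)$. The element
$f$ belongs to an $s\ell_2$-triple $\{e,x,f\}$ in the even part, and $k\in\CC$.
The algebra $W^k(\fg,f)$ is freely generated by fields $J^i$, indexed by a basis
of the centralizer $\fg^f$. Up to free fields, the usual superconformal algebras
belong to this family. Kac and Wakimoto showed in \cite{KW2} that the Ramond
sector and all other twisted sectors can be treated together, and obtained free
field realizations and determinant formulas for them.

The Virasoro, Neveu--Schwarz and Ramond algebras possess one more basic tool,
through which their representation theory enters string theory. If the central
charges of two modules add up to the critical value ($26$ for the Virasoro
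algebra, $15$ for the other two), then their tensor product with the ghost Fock
space carries a differential, the BRST operator \cite{F,FGZ}. Its cohomology,
called semi-infinite, is the space of physical states. It is closely tied to
the Feigin--Fuchs duality between Verma modules of central charges $c$ and $26-c$
\cite{FF}. The formula for the BRST operator uses the linearity of the
commutation relations, and the relations of $W^k(\fg,f)$ are in general
non-linear. Whether a BRST operator exists for every $W$-algebra is an old
question of the theory of $W$-strings, see \cite{BMP}. We answer it affirmatively.

Let $k+k'=-2h^\vee$, where $h^\vee$ is the dual Coxeter number. Put
$W=W^k(\fg,f)$ and $W'=W^{k'}(\fg,-f)\cong W^{k'}(\fg,f)$. To a generator $J^i$
of conformal weight $\Delta_i$ attach ghosts $b_i,c^i$ of the opposite parity and
of conformal weights $\Delta_i$ and $1-\Delta_i$. Our main result
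(Theorem~\ref{th:main}) states that for all $\fg$, $f$ and $k$ there is a field
\[
 q=\sum_i(-1)^{p(J^i)}(J^i+J'^i)\,c^i+\text{terms with more factors or with derivatives}
\]
of conformal weight $1$ and ghost number $1$, whose residue $Q$ satisfies $Q^2=0$.
It is a differential polynomial in the $J^i,J'^i,b_i,c^i$ if $\fg$ is a Lie
algebra, and also for all minimal $W$-algebras, hence for all the superconformal
algebras of \cite{KW2}. In the remaining cases $q$ may be an infinite series, but
$Q$ is still a well-defined operator on modules.

Thus every pair of positive energy modules over $W$ and $W'$, twisted by the same
automorphism, has semi-infinite cohomology. We compute it for a Verma module
paired with a dual Verma module, together with the mass shell condition
(Theorem~\ref{th:red}). We deduce that homomorphisms between Verma modules over
$W$ correspond bijectively to homomorphisms, in the opposite direction, between
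Verma modules over $W'$ (Theorem~\ref{th:dual}). If the simple quotient of $W'$
is one-dimensional, we get a BRST operator for $W$ alone. This gives the critical
BRST operator of $W_N$, at $c=(N-1)(4N^2+4N+2)$, for every $N$.

The known BRST operators for non-linear algebras were found by direct
computation: for $W_3$ by Thierry-Mieg \cite{T}, for $W_4$ and $WB_2$ in
\cite{H,Z}, and for a class of quadratic algebras, including many superconformal
ones, in \cite{SSN,KS}. Bershadsky, Lerche, Nemeschansky and Warner found the
operator for a product of two $W_3$ algebras \cite{BLNW1}, and proposed to obtain
the one for $W_N$ from the reduction of $s\ell(N|N-1)$ \cite{BLNW2}. The closest
mathematical result is due to Dhillon \cite{D}. For a Lie algebra $\fg$,
principal $f$ and untwisted modules, he defined semi-infinite cohomology as a
pairing of derived categories, without a ghost complex, and proved the duality of
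Verma modules. As far as we know, a general construction of the BRST field has not
been given before.

The proof does not use the commutation relations of $W$. We start from the BRST
complex of the affine superalgebra $\hat\fg$ and complete it at the point $(f,-f)$.
The completed affine vertex algebra splits into free fields and $W$
(Theorem~\ref{th:split}). This is a vertex algebra version of Losev's
decomposition theorem \cite{L}; related microlocal methods appear in \cite{AKM}.
The free fields cancel against the superfluous ghosts, by an argument modelled on
the construction of minimal $L_\infty$-models \cite{Ko}, and what remains is $q$.
We do not prove that $q$ is unique, and we do not compare our cohomology with the
pairing of \cite{D}.

\section{An overview of filtered vertex algebras}\label{sec:1}

Let $\Gamma$ be the group of automorphisms of $\fg$ that preserve $(\,.\,|\,.\,)$
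and fix $e,x,f$. It is reductive. All our vertex algebras are superalgebras with
an action of $\Gamma$ and two $\Gamma$-invariant gradings, by conformal weight
$\Delta\in\frac12\ZZ$ and by ghost number. Homomorphisms respect these structures.
When we lift an element from an associated graded space, we choose a homogeneous
lift, which is $\Gamma$-invariant if the element is. We write $p$ for the parity
and $\Pi$ for its reversal. A sign $\pm$ depends only on parities.

Let $A$ be a finite-dimensional superspace with an even skew-supersymmetric form
$\langle\,.\,,.\,\rangle$, possibly degenerate. Denote by $F(A)$ the vertex algebra
freely generated by $A$ with $[a_\lambda b]=\langle a,b\rangle$. As a space it is
the free supercommutative algebra on $\bigoplus_{n\geq0}\partial^nA$. The
\emph{order} of a monomial is the number of its factors plus twice the number of
its derivatives. Let $F(A)_+$ be the span of the non-constant monomials.

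A \emph{filtered vertex algebra} is a vertex algebra $V$ with a separated
decreasing filtration by $\Gamma$-invariant graded subspaces $\F^p$, $p\in\ZZ$,
such that $\F^p=V$ for $p\leq0$,
\begin{equation}\label{eq:filt}
 \partial\F^p\subset\F^{p+2},\qquad
 (\F^p)_{(n)}\F^r\subset\F^{p+r-2n-2}\quad(n\in\ZZ),
\end{equation}
and the vertex algebra $\gr V$ is isomorphic to some $F(A)$, graded by order. The
image of $v\in\F^p$ in $\gr^pV$ is its \emph{symbol} $\bar v$. The algebras $F(A)$
are filtered, and so are tensor products of filtered vertex algebras.

\begin{example}\label{ex:aff}
Let $\fg=\bigoplus\fg_j$ be the eigenspace decomposition of $\ad x$. In the
universal affine vertex algebra $V^k(\fg)$ put $\xi_a=a+(f|a)\vac$, and give
$\xi_a$ the conformal weight $1-j$ for $a\in\fg_j$. Then
\[
 [{\xi_a}_\lambda\xi_b]=\langle a,b\rangle+\xi_{[a,b]}+\lambda k(a|b),
 \qquad\text{where }\langle a,b\rangle=-(f|[a,b]).
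\]
Let $\F^p$ be the span of the vectors
$\xi_{a_1(-n_1)}\cdots\xi_{a_s(-n_s)}\vac$ with $n_i\geq1$ and $\sum(2n_i-1)\geq p$.
Assign the order $-2n-1$ to the mode $\xi_{a(n)}$. In the commutator of two modes,
the term coming from $\langle a,b\rangle$ has order equal to the sum of their
orders, and the other terms have larger order. Hence
$\xi_{a(n)}\F^p\subset\F^{p-2n-1}$, and $\F^p$ has a basis of ordered monomials.
The formula for the modes of $\xi_{a(-n)}v$ gives (\ref{eq:filt}) by induction.
Thus $V^k(\fg)$ is filtered, and $\gr V^k(\fg)=F(\fg)$ for the form
$\langle\,.\,,.\,\rangle$, whose kernel is $\fg^f$.
\end{example}

Denote by $\hat V$, or $V^\wedge$, the direct sum of the completions of the
bihomogeneous components of $V$. All products extend to $\hat V$ by continuity.
The product $a_{(n)}b$ need not vanish for large $n$. However, the $j$th term of
each sum in the Borcherds identity and in the skew-symmetry formula lies in
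$\F^{2j-\mathrm{const}}$, so these identities remain valid. In particular,
$\fL(V)=\hat V/\partial\hat V$ is a Lie superalgebra for the bracket
$[a,b]=a_{(0)}b$, and
\[
 [\F^p,\F^r]\subset\F^{p+r-2}.
\]
Since $\partial$ is injective on $F(A)_+$, we have
$\partial\hat V\cap\F^{p+2}=\partial\F^p$. So $\partial\hat V$ is closed, the
components of $\fL(V)$ are complete, and $\gr\fL(V)=F(A)/\partial F(A)$.

\begin{lemma}\label{lem:hom}
Let $d$ be an odd $\Gamma$-invariant operator on $A$, of conformal weight $0$ and
ghost number $1$, whose kernel equals its image. Extend it to a derivation of the
supercommutative algebra $F(A)$ commuting with $\partial$. Then there is an odd
$\Gamma$-invariant operator $\eta$ on $F(A)_+$ that preserves the order, commutes
with $\partial$, and satisfies $d\eta+\eta d=1$.
\end{lemma}

\begin{proof}
Choose an odd invariant operator $s$ on $A$ with $ds+sd=1$ and extend it in the
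same way. Then $ds+sd$ counts the factors of a monomial. Divide $s$ by this number.
\end{proof}

We call $q\in\F^2\hat V$ a \emph{charge} if it is odd, $\Gamma$-invariant, of
conformal weight $1$ and ghost number $1$, and $q_{(0)}q\in\partial\hat V$. Then
$q_{(0)}$ is a derivation of all products, and its square is $0$.

\begin{proposition}\label{prop:min}
Let $B=F(A)$, let $D$ be a filtered vertex algebra, and let $q$ be a charge in
$(B\otimes D)^\wedge$ with symbol $q_B+\bar q_D$, where $q_B\in B$ and
$\bar q_D\in\gr^2D$. Suppose that the kernel of $d=q_{B(0)}$ on $A$ equals its
image. Then there are an automorphism $g$ of $(B\otimes D)^\wedge$, inducing the
identity on $\gr$, and a charge $q_D\in\hat D$ with symbol $\bar q_D$, such that
\[
 g(q)\equiv q_B+q_D \mod \partial(B\otimes D)^\wedge .
\]
\end{proposition}

\begin{proof}
We have $\fL(B\otimes D)=\fL(D)\oplus\fL_+$, where $\fL_+$ is the image of
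$(B_+\otimes D)^\wedge$. The subspace $\fL_+$ is stable under brackets with
$\fL(D)$ and with $q_B$, and $[q_B,\fL(D)]=0$. The element $q_B$ is quadratic in
$A$, so $d$ acts on $B$ as in Lemma~\ref{lem:hom}. The $\fL_+$-component of the
symbol of $[q,q]=0$ gives $[q_B,q_B]=0$.

Suppose that $q=q_B+q'+r$ in $\fL(B\otimes D)$, with $q'\in\fL(D)$ and
$r\in\F^p\fL_+$, $p\geq3$. Initially this holds with $p=3$. Since
$[r,r]\in\F^{2p-2}\subset\F^{p+1}$, the $\fL_+$-component of $[q,q]=0$ gives
$\bar Q\bar r=0$, where $\bar Q=d+\bar q_{D(0)}$. The operator $\eta\otimes1$
commutes with $\partial$ and anticommutes with $\bar q_{D(0)}$. Hence
$\bar r=\bar Q\bar y$ for $\bar y=\eta\bar r$. Lift $\bar y$ to $y\in\F^p$. This
element is even, invariant, of conformal weight $1$ and ghost number $0$. The
derivation $y_{(0)}$ raises the order by at least $p-2>0$, so $\exp y_{(0)}$ is
an automorphism, and
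\[
 (\exp y_{(0)})q\equiv q-[q,y]\equiv q_B+q'\mod\F^{p+1}.
\]
So we may replace $p$ by $p+1$. The product of the successive automorphisms
converges, and in the limit $r=0$. Then $[q,q]=0$ reads $[q',q']=0$, and we take
for $q_D$ a representative of $q'$.
\end{proof}

\section{The completed affine vertex algebra}\label{sec:2}

We recall what we need from \cite{KRW,KW1}. Let $\{u_\alpha\}_{\alpha\in S_+}$ be
a homogeneous basis of $\fg_+=\bigoplus_{j>0}\fg_j$, with the subset $S_{1/2}$
indexing a basis of $\fg_{1/2}$. Put
\[
 \C=V^k(\fg)\otimes F(\Pi\fg_+\oplus\Pi\fg_+^*)\otimes F(\fg_{1/2}).
\]
The second factor has dual generators $\varphi_\alpha,\varphi^\alpha$, of ghost
numbers $-1$ and $1$. The third has generators $\Phi_\alpha$ and the form
$(f|[\,.\,,.\,])$. The algebra $W=W^k(\fg,f)$ is the cohomology of $\C$ for the
zero mode of
\begin{equation}\label{eq:DS}
 q^{\rm DS}=\sum_{\alpha\in S_+}(-1)^{p(u_\alpha)}\xi_{u_\alpha}\varphi^\alpha
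 +\sum_{\alpha\in S_{1/2}}\varphi^\alpha\Phi_\alpha
 +(\text{a term cubic in }\varphi_\alpha,\varphi^\alpha).
\end{equation}
This element is a charge. Let $\C^-\subset\C$ be generated by the $\varphi^\alpha$,
the $\Phi_\alpha$ and the currents
$J^{(a)}=a+(\text{a term quadratic in }\varphi_\alpha,\varphi^\alpha)$ for
$a\in\bigoplus_{j\leq0}\fg_j$. These elements generate $\C^-$ freely, their
conformal weights are at least $\frac12$, and their $\lambda$-brackets are linear
up to constants. By \cite[Theorem 4.1]{KW1}, $W$ is identified with the
subalgebra of closed elements of ghost number $0$ in $\C^-$. It is freely
generated by elements $J^{\{a\}}$ of conformal weight $1+j$, where $a$ runs over
bases of the spaces $\fg^f\cap\fg_{-j}$, $j\geq 0$. Moreover,
\begin{equation}\label{eq:gen}
 \begin{gathered}
 J^{\{a\}}-J^{(a)}\text{ is a combination of monomials in the generators of }\C^-,\\
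 \text{each having at least two factors or a derivative.}
 \end{gathered}
\end{equation}
We choose the map $a\mapsto J^{\{a\}}$ linear and $\Gamma$-equivariant. Let
$\F^pW$ be the span of the ordered monomials in the $\partial^nJ^{\{a\}}$ of order
at least $p$.

Put $U=[e,\fg]$. Then $\fg=U\oplus\fg^f$, $\fg_+\subset U$, and
$\langle\,.\,,.\,\rangle$ is non-degenerate on $U$. So
$\gr V^k(\fg)=F(U)\otimes F(\fg^f)$, and the second factor is commutative.

\begin{theorem}\label{th:split}
The vertex algebra $W$ is filtered, with $\gr W=F(\fg^f)$, and there is a filtered
isomorphism
\[
 V^k(\fg)^\wedge\cong(F(U)\otimes W)^\wedge
\]
which induces the identity on $\gr$.
\end{theorem}

\begin{proof}
Write $V=V^k(\fg)$.

\emph{Step 1. There is a map $\phi:U\to\F^1\hat V$ with
$\phi(a)\equiv\xi_a\bmod\F^2$ and
$[\phi(a)_\lambda\phi(b)]=\langle a,b\rangle$.}
We use the exactness of the variational complex (cf.\ \cite{BDK}) in the following
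form. Let $\{u_i\}$ be a homogeneous basis of $U$. Let $\Theta=F(\Pi U^*)$, with
the zero form and dual generators $\vartheta^i$ of ghost number $1$ and conformal
weight $1-\Delta(\xi_{u_i})$. To a map $\phi$ with the required symbol attach the
odd element $\Lambda=\sum_i\vartheta^i\phi(u_i)$ of $\fL(\Theta\otimes V)$. We have
\[
 [\Lambda,\Lambda]=\sum_{i,j}\sum_{n\geq0}\pm\frac{\partial^n\vartheta^i}{n!}\,
 \vartheta^j\,\phi(u_i)_{(n)}\phi(u_j).
\]
Let $\Omega\in\Theta$ be the same expression with $\phi(u_i)_{(n)}\phi(u_j)$
replaced by $\delta_{n,0}\langle u_i,u_j\rangle$. It is central. Put
$\omega=[\Lambda,\Lambda]-\Omega$. Then $\omega\in\F^3$, and $[\Lambda,\omega]=0$
by the Jacobi identity.

Suppose that $\omega\in\F^p$, $p\geq3$. The operator $\bar\Lambda_{(0)}$ on
$\Theta\otimes F(U)\otimes F(\fg^f)$ is the derivation that kills $\Theta$ and
$F(\fg^f)$ and maps $U$ isomorphically onto $\Pi U^*$. It kills $\bar\omega$, which
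is quadratic in the $\vartheta^i$. By Lemma~\ref{lem:hom} for $A=U\oplus\Pi U^*$,
we get $\bar\omega=[\bar\Lambda,\bar\psi]$ with $\bar\psi$ linear in the
$\vartheta^i$ and their derivatives. Modulo the image of $\partial$ we may write
$\psi=\sum\vartheta^i\psi_i$ with $\psi_i\in\F^{p-1}$. After replacing $\phi(u_i)$
by $\phi(u_i)-\frac12\psi_i$ we have $\omega\in\F^{p+1}$.

In the limit $\omega=0$. Take the variational derivative of this equation with
respect to $\vartheta^j$. By skew-symmetry of the $\lambda$-bracket, the result is
\[
 2\sum_{i,n}\pm\frac{\partial^n\vartheta^i}{n!}
 \bigl(\phi(u_i)_{(n)}\phi(u_j)-\delta_{n,0}\langle u_i,u_j\rangle\bigr)=0,
\]
which is the required relation.

\emph{Step 2. Decoupling the free fields} (cf.\ \cite{GS}). Let
$\langle u_i,u^j\rangle=\delta_{ij}$ and put
\[
 \mathbf N=\sum_i\sum_{n\geq0}\phi(u^i)_{(-n-1)}\phi(u_i)_{(n)}.
\]
The series converges on $\hat V$, because its $n$th term takes values in
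$\F^{2n+1}$. The operator $\mathbf N$ preserves the filtration, and on $\gr V$ it
counts the factors from $F(U)$. Let $R\subset\hat V$ be formed by the generalized
$0$-eigenspaces of $\mathbf N$ on the finite-dimensional spaces $\hat V/\F^p$.
Then $\gr R=F(\fg^f)$. For $n\geq0$ the operator $\phi(a)_{(n)}$ lowers the
eigenvalues of $\mathbf N$ by $1$, so it kills $R$. Conversely, a vector killed by
all these operators is killed by $\mathbf N$. Thus $R$ is the commutant of
$\phi(U)$. Its conformal weights are non-negative and its weight spaces are
finite-dimensional, so it is a filtered vertex algebra. The multiplication
$F(U)\otimes R\to\hat V$ is a homomorphism which is bijective on $\gr$. Therefore
$\hat V\cong(F(U)\otimes R)^\wedge$.

\emph{Step 3. Identification of $R$ with $W$.} By Step 2,
$\hat\C=(F(A)\otimes R)^\wedge$, where
$A=U\oplus\fg_{1/2}\oplus\Pi\fg_+\oplus\Pi\fg_+^*$. By (\ref{eq:DS}), the symbol
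$q_B$ of $q^{\rm DS}$ lies in $B=F(A)$. Its zero mode $d$ acts on $A$ as the complex
\[
 0\to\Pi\fg_+\to U\oplus\fg_{1/2}\to\Pi\fg_+^*\to0 .
\]
The first map is injective. The second is its transpose up to signs, hence is
surjective. Since $\dim U+\dim\fg_{1/2}=2\dim\fg_+$, the complex is exact. So
Proposition~\ref{prop:min} applies. The resulting charge in $R$ is zero, because
$R$ has ghost number $0$. Thus an automorphism $g$ carries $q^{\rm DS}_{(0)}$ to $d$.

Let $\pi:\hat\C\to R$ be the projection along $(B_+\otimes R)^\wedge$. By
Lemma~\ref{lem:hom}, a $d$-closed element lies in $\ker\pi$ if and only if it is
exact. Hence $\pi$ is a homomorphism on closed elements, and $\pi g:W\to R$ is a
homomorphism. By (\ref{eq:gen}), $\pi g(J^{\{a\}})$ has symbol $\xi_a$. So $\pi g$
maps the ordered monomials in the $\partial^nJ^{\{a\}}$ to elements whose symbols
form a basis of $\gr R$. It is therefore a filtered isomorphism.
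\end{proof}

\section{The BRST complex}\label{sec:3}

The Killing form of $\fg$ is $2h^\vee(\,.\,|\,.\,)$. Fix $k,k'\in\CC$ with
\[
 k+k'=-2h^\vee ,
\]
and let $W=W^k(\fg,f)$, $W'=W^{k'}(\fg,-f)$. The automorphism $\exp(\pi i\ad x)$
commutes with $\Gamma$ and identifies $W'$ with $W^{k'}(\fg,f)$.

For $\fa=\fg$, $U$ or $\fg^f$ define the ghost system
$\Gh(\fa)=F(\Pi\fa\oplus\Pi\fa^*)$. A homogeneous basis $\{u_i\}$ of $\fa$, with
$u_i\in\fg_{m_i}$, gives generators $b_i,c^i$ with $[{b_i}_\lambda c^j]=\delta_{ij}$.
They have conformal weights $1-m_i$, $m_i$ and ghost numbers $-1$, $1$. For
$\fa=\fg^f$ we denote the basis by $\{a_i\}$, the corresponding generators of $W$
and $W'$ by $J^i$ and $J'^i$, and their conformal weight by $\Delta_i$. Put
\[
 \D=W\otimes W'\otimes\Gh(\fg^f).
\]

\begin{theorem}\label{th:main}
{\rm(a)} There is a charge $q\in\hat\D$ such that
\begin{equation}\label{eq:q}
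 q\equiv\sum_i(-1)^{p(a_i)}(J^i+J'^i)\,c^i\mod\F^3 .
\end{equation}
In particular, $Q=q_{(0)}$ is a $\Gamma$-invariant odd derivation with $Q^2=0$.

{\rm(b)} Suppose that $|\Delta_i-\Delta_j|<1$ whenever $a_i$ and $a_j$ are both
odd. Then $\hat\D=\D$, so that $q$ is a differential polynomial. This holds for
all Lie algebras $\fg$ and for all minimal $W$-algebras.
\end{theorem}

\begin{proof}
(a) Let $\K=V^k(\fg)\otimes V^{k'}(\fg)\otimes\Gh(\fg)$, and mark the currents of
the second factor by a prime. Choose a basis $\{u_i\}$ of $\fg$ compatible with
$\fg=U\oplus\fg^f$, and write $[u_i,u_j]=\sum_\ell C^\ell_{ij}u_\ell$. The BRST
field of the affine superalgebra is
\[
 q^{\rm aff}=\sum_i(-1)^{p(u_i)}(u_i+u_i')\,c^i
 -\frac12\sum_{i,j,\ell}(-1)^{p(u_i)p(u_\ell)}C^\ell_{ij}:b_\ell c^ic^j: .
\]
By the standard computation with Wick's theorem \cite{F,FGZ},
$q^{\rm aff}_{(0)}q^{\rm aff}$ is a multiple of
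$(k+k'+2h^\vee)\sum\pm(u_i|u_j)(\partial c^i)c^j$, so it vanishes.

Filter $V^k(\fg)$ as in Example~\ref{ex:aff}, and filter $V^{k'}(\fg)$ in the same
way using $-f$. Thus $\xi'_a=a'-(f|a)\vac$. The constants cancel in the sum:
\[
 a+a'=\xi_a+\xi'_a .
\]
Hence $q^{\rm aff}$ lies in $\F^2$ and is a charge. Let $U'$ be the space $U$ with
the opposite form. Applying Theorem~\ref{th:split} to both affine factors, we get
\[
 \hat\K=(B\otimes\D)^\wedge,\qquad B=F(U\oplus U'\oplus\Pi U\oplus\Pi U^*).
\]
The symbol of $q^{\rm aff}$ is $\sum_i(-1)^{p(u_i)}(\xi_{u_i}+\xi'_{u_i})c^i$. The
terms with $u_i\in U$ form an element $q_B\in B$, and those with $u_i\in\fg^f$
form the symbol of the right-hand side of (\ref{eq:q}). The zero mode of $q_B$
acts on the generators of $B$ as the complex
\[
 0\to\Pi U\to U\oplus U'\to\Pi U^*\to0 .
\]
The first map is the diagonal embedding and the second is its transpose up to
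signs, so the complex is exact. Proposition~\ref{prop:min} gives an automorphism
$g$ of $\hat\K$ and a charge $q\in\hat\D$ that satisfies (\ref{eq:q}), with
\begin{equation}\label{eq:normal}
 g\,q^{\rm aff}_{(0)}\,g^{-1}=q_{B(0)}+Q .
\end{equation}

(b) Choose a real $t$ with $\Delta_i-1<t<\Delta_i$ for all odd $a_i$, and add $t$
times the ghost number to the conformal weight. Then all even variables among the
$\partial^nJ^i$, $\partial^nJ'^i$, $\partial^nb_i$, $\partial^nc^i$ have positive
weight. Only finitely many variables have weight below a given bound, and an odd
variable occurs at most once in a monomial. So the bihomogeneous components of
$\D$ are finite-dimensional. In a minimal $W$-algebra the odd generators have
conformal weight $1$ or $\frac32$.
\end{proof}

For $k\neq-h^\vee$ the algebras $W$ and $W'$ have conformal vectors $L$ and $L'$
\cite{KRW}. Let $L^{\rm gh}$ be the quadratic conformal vector of $\Gh(\fg^f)$ for
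which $b_i$ and $c^i$ are primary of weights $\Delta_i$ and $1-\Delta_i$, and put
$L^{\rm tot}=L+L'+L^{\rm gh}$.

\begin{proposition}\label{prop:L}
If $k\neq-h^\vee$, then $L^{\rm tot}=Q\beta+\partial^2y$ for some
$\Gamma$-invariant $\beta,y\in\hat\D$.
\end{proposition}

\begin{proof}
Let $(u_i|u^j)=\delta_{ij}$, and let $b_x$ be the ghost attached to $x$. It is
well known \cite{KaS} that the image under $q^{\rm aff}_{(0)}$ of
\[
 \frac1{2(k+h^\vee)}\sum_i(-1)^{p(u_i)}b_i(u^i-u'^i)
\]
is the sum of the two Sugawara vectors and the ghost conformal vector with weights
$(1,0)$. The image of $b_x$ is the total current of $x$. Adding its derivative, we
obtain an exact element $\mathbf L\in\K$ with $\mathbf L_{(0)}=\partial$ and
$\mathbf L_{(1)}=\Delta$.

Let $\pi:\hat\K\to\hat\D$ be the projection along $(B_+\otimes\D)^\wedge$. By
(\ref{eq:normal}) we have $\pi g(\mathbf L)=Q\beta$ for some invariant $\beta$.
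Also $\pi(v)_{(n)}w=\pi(v_{(n)}w)$ for $v\in\hat\K$, $w\in\hat\D$. Since $g$ commutes
with $\partial$ and $\Delta$, the element $v=L^{\rm tot}-Q\beta$ satisfies
$v_{(0)}=v_{(1)}=0$ on $\hat\D$. By skew-symmetry, $v_{(0)}L^{\rm tot}=0$ reads
\[
 \partial v-2\partial v+\sum_{n\geq2}\frac{(-\partial)^n}{n!}L^{\rm tot}_{(n)}v=0 .
\]
Hence $v=\partial z$, where $z$ has conformal weight $1$ and $z_{(0)}=-v_{(1)}=0$.
It remains to show that $z\in\partial\hat\D$.

For each ghost generator $\gamma$, the equation $z_{(0)}\gamma=0$ gives
$\sum_n\frac1{n!}(-\partial)^n\gamma_{(n)}z=0$. The operator counting ghost factors
is $\sum_{s}\sum_{n\geq0}\gamma^s_{(-n-1)}\gamma_{s(n)}$, for dual bases of
generators. Integrating by parts, we see that it maps $z$ into $\partial\hat\D$. As
it commutes with $\partial$, we get $z\equiv J^{\{a\}}+J'^{\{a'\}}$ modulo
$\partial\hat\D$, with $a,a'\in\fg^f\cap\fg_0$. The zero mode of $J^{\{a\}}$ acts on
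the symbols of the generators of $W$ by $\ad a$, so $[a,\fg^f]=0$. Since $a$
commutes with $e$, and $\fg^f$ generates $\fg$ under $\ad e$, we obtain $a=0$.
Likewise $a'=0$.
\end{proof}

\section{Semi-infinite cohomology of twisted modules}\label{sec:4}

As in \cite{KW2}, let $\sigma\in\Gamma$ be diagonalizable with eigenvalues of
modulus $1$, and choose the $a_i$ to be its eigenvectors. On a $\sigma$-twisted
module the field of $J^i$ is $\sum J^i_nz^{-n-\Delta_i}$, where $n\in\nu_i+\ZZ$ and
$0\leq\nu_i<1$. We shall use the relation between twisted fields and normally
ordered products \cite[Section 1]{KW2}:
\begin{equation}\label{eq:tw}
 :a^{\rm tw}(z)b^{\rm tw}(z):\;=\sum_{j\geq0}\binom{s_a}{j}(a_{(j-1)}b)^{\rm tw}(z)\,z^{-j}.
\end{equation}
Here the number $s_a$ records the splitting of $a^{\rm tw}(z)$ into creation and
annihilation parts.

By a \emph{module} we mean a $\sigma$-twisted positive energy module
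$N=\bigoplus_{n\geq0}N_n$. That is, $J^i_mN_n\subset N_{n-m}$, and $N_n\neq0$ for
only finitely many $n$ in any bounded interval. We call $n$ the \emph{energy}.
Let $Z$ be the $\sigma$-twisted Zhu algebra of $W$ \cite{DK}. It acts on the space
$\Sing_nN$ of vectors in $N_n$ killed by all positive modes.

Let $\fU$ be the algebra of modes of twisted $W$-modules, with its usual degreewise
completion. Put $\mathcal P=\fU/\fU\fU_{>0}$ and $\mathcal P^*=\fU/\fU_{<0}\fU$,
taking closures of the ideals. The component of energy $0$ in either space is $Z$.
For a $Z$-module $E$ we have the \emph{Verma module} and the \emph{dual Verma module}
\[
 M(E)=\mathcal P\otimes_ZE,\qquad M^*(E)=\bigoplus_n\Hom_Z(\mathcal P^*_n,E).
\]
For any $N$ there is a canonical map $N\to M^*(N_0)$. Its kernel is the largest
graded submodule that meets $N_0$ trivially. The corresponding objects for $W'$ are
marked by a prime.

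Define the \emph{degree} of $J^i$, of its derivatives and of its modes to be
$|J^i|=\Delta_i-\frac14$, and extend it additively to monomials. Below, $S$ denotes
the free supercommutative algebra.

\begin{lemma}\label{lem:PBW}
The spaces $Z$, $M(E)$ and $M^*(E)$ have increasing filtrations, finite on each
$M(E)_n$ and $M^*(E)_n$, with the following properties. The modes of a monomial of
degree $p$ in $W$ raise the filtration by at most $p$, and:

{\rm(a)} $\gr Z=S(J^i_0:\nu_i=0)$;

{\rm(b)} $\gr M(E)=S(J^i_m:m<0)\otimes E$, where $J^i_m$ acts by multiplication
for $m<0$ and by zero for $m\geq0$;

{\rm(c)} $\gr M^*(E)=\bigoplus_n\Hom(S(J^i_m:m>0)_n,E)$, where $J^i_m$ acts by the
transpose of multiplication for $m>0$ and by zero for $m\leq0$.
\end{lemma}

\begin{proof}
For $t\geq0$ the element $J^i_{(t)}J^j$ has conformal weight at most
$\Delta_i+\Delta_j-1$. So it is a combination of monomials of degree at most
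$|J^i|+|J^j|-\frac12$. By (\ref{eq:tw}), the commutator formula and induction, the
modes of a monomial of degree $p$ are (convergent) sums of products of modes of
generators of total degree at most $p$, and the $J^i_m$ supercommute up to terms of
smaller degree. Hence $\mathcal P$ is spanned by ordered products of the $J^i_m$
with $m\leq0$, the zero modes standing on the right.

To prove that these products are independent, use the embedding $W\subset\C^-$. The
twisted modes of the generators of $\C^-$ and the constants form a Lie
superalgebra. So the analogue of $\mathcal P$ for $\C^-$ has a
Poincar\'e--Birkhoff--Witt basis. Give the generators of $\C^-$ the degree
$\Delta-\frac14$ as well. By (\ref{eq:gen}), the leading term of $J^i_m$ is
$J^{(a_i)}_m$, and independence follows.

The same argument applies to $\mathcal P^*$. Thus (a) holds, and $\mathcal P$ and
$\mathcal P^*$ are free over $Z$, with bases of ordered monomials in the negative,
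respectively positive, modes. Filter $M(E)$ by the degree of these monomials and
give $M^*(E)$ the dual filtration. This yields (b) and (c).
\end{proof}

Let $\Gh^\sigma$ be the twisted Fock module of $\Gh(\fg^f)$. Its vacuum vector has
energy and ghost number $0$, and is killed by the $b_{i,n}$ with $n\geq0$ and the
$c^i_n$ with $n>0$. For modules $N$ over $W$ and $N'$ over $W'$ put
\[
 C(N,N')=N\otimes N'\otimes\Gh^\sigma .
\]
This twisted $\D$-module is graded by energy and by ghost number. For a
$\sigma$-invariant $y\in\D$ of integral conformal weight $\Delta$, let
$o(y)=y_{(\Delta-1)}$ be its energy preserving mode.

\begin{proposition}\label{prop:cont}
Fix $v\in C(N,N')$, a conformal weight $\Delta$ and a ghost number $m$. Then
$o(y)v=0$ for all but finitely many monomials $y\in\D$ of conformal weight $\Delta$
and ghost number $m$.
\end{proposition}

\begin{proof}
Write $y=w\otimes\gamma$, where $\gamma$ is the ghost part. By (\ref{eq:tw}), the
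field of $\gamma$ is a combination of products of ghost fields, normally ordered
with respect to the vacuum of $\Gh^\sigma$. They are obtained from $\gamma$ by
deleting pairs $(\partial^rb_i,\partial^sc^i)$, and each such pair has conformal
weight at least $1$.

Suppose that a normally ordered product of ghost modes contributes to $o(y)v$. The
energy of $v$ bounds the number of its non-zero modes. The degree of $v$ in the
$c^i_0$ bounds the number of its factors $b_{i,0}$. Then $m$ bounds the number of
its factors $c^i_0$. So the number of undeleted factors of $\gamma$ is at most some
$r$, independent of $y$. Their total conformal weight is at least $-r\max\Delta_i$,
and $\Delta(w)\geq0$. Hence at most $\Delta+r\max\Delta_i$ pairs are deleted. Thus
the number of factors of $\gamma$ is bounded, and this leaves finitely many
monomials of conformal weight $\Delta$.
\end{proof}

So $o(y)$ is defined for $\sigma$-invariant $y\in\hat\D$. By continuity,
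$[o(q),o(y)]=o(Qy)$ and $o(\partial y)=-\Delta(y)o(y)$. Therefore $o(q)^2=0$. We
write $Q$ for $o(q)$ and denote by $H^i(N,N')_n$ the cohomology of $(C(N,N'),Q)$ in
ghost number $i$ and energy $n$. This is the \emph{semi-infinite cohomology} of the
pair $N,N'$. A short exact sequence in either argument gives a long exact sequence.
Put
\begin{equation}\label{eq:a}
 a_\sigma=\frac12\sum_i(-1)^{p(a_i)}\bigl(\Delta_i(\Delta_i-1)+\nu_i(1-\nu_i)\bigr).
\end{equation}
By the usual formula for free fields, $L^{\rm gh}_0$ acts on the vacuum of
$\Gh^\sigma$ by $-a_\sigma$.

The next theorem extends the vanishing theorems of \cite{F,FGZ}.

\begin{theorem}\label{th:red}
There is an anti-isomorphism of superalgebras $\tau:Z'\to Z$, with
$\tau(J'^i_0)=-J^i_0+$ terms of smaller degree, which has the following
properties. Let $P$ be the quotient of $Z\otimes Z'$ by the left ideal generated by
all $z'-\tau(z')$, and let $E$, $E'$ be modules over $Z$, $Z'$.

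{\rm(a)} $H^i(M(E),M'^*(E'))_n=0$ for $n>0$ and all $i$.

{\rm(b)} If $N_0=E$ and $N'_0=E'$, then
$H^i(N,N')_0=\Ext^i_{Z\otimes Z'}(P,E\otimes E')$. If $\dim E<\infty$, this is
$\Ext^i_{Z'}(E^\vee,E')$, where $E^\vee$ is the dual of $E$, regarded as a left
$Z'$-module via $\tau$.

{\rm(c)} If $k\neq-h^\vee$, then $L_0^{\rm tot}$ acts by zero on all $H^i(N,N')$,
and $\tau(L'_0)=a_\sigma-L_0$.
\end{theorem}

\begin{proof}
Grade $\Gh^\sigma$ by giving all modes of $b_i$ the degree $|J^i|$ and all modes of
$c^i$ the degree $-|J^i|$. Consider a monomial of $q$ with $r$ factors from the
$J^i,J'^i$, with $s$ factors $b$, hence $s+1$ factors $c$, and with $t$ derivatives.
Its conformal weight is $1$, so its degree equals
\begin{equation}\label{eq:deg}
 -s-t-\tfrac14(r-1).
\end{equation}
The case $r=s=t=0$ does not occur, since $q\in\F^2$. So the degree is negative,
except when $r=1$ and $s=t=0$. These are the terms displayed in (\ref{eq:q}).

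(a) Filter the complex by Lemma~\ref{lem:PBW} and this grading. The filtration is
finite in each energy and ghost number. By (\ref{eq:deg}),
\[
 \gr Q=\sum_i\sum_{m>0}\pm J^i_{-m}c^i_m+\sum_i\sum_{m>0}\pm J'^i_mc^i_{-m}.
\]
The first sum is the Koszul differential on $S(J^i_{-m},b_{i,-m}:m>0)$. The second
is the transpose of a Koszul differential. The remaining tensor factor
$E\otimes E'\otimes S(c^i_0)$ has energy $0$. By the K\"unneth formula, $\gr Q$ is
exact in positive energy, and hence so is $Q$.

(b) The part of energy $0$ is $E\otimes E'\otimes S(c^i_0)$. On it
$o(w\otimes w'\otimes\gamma)$ acts as the product of the zero modes of the three
factors. So $Q$ acts by matrices with entries in $Z\otimes Z'$ that do not depend on
$E$ and $E'$. In other words, this complex is $\Hom_{Z\otimes Z'}(K,E\otimes E')$,
where
\[
 K=(Z\otimes Z')\otimes S(c^i_0)^*
\]
is a complex of free left modules and the star denotes the graded dual. (To see that
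$K$ is a complex, take $E=Z$ and $E'=Z'$.) By (\ref{eq:deg}) and
Lemma~\ref{lem:PBW}(a), $\gr K$ is the Koszul complex of the elements
$J^i_0+J'^i_0$, which are part of a system of free generators of $\gr(Z\otimes Z')$.
The filtration on each term of $K$ is bounded below. Hence $K$ is a resolution of a
cyclic module $P$, and
\[
 \gr P=\gr(Z\otimes Z')/(J^i_0+J'^i_0).
\]
It follows that the generator $\mathbf p$ of $P$ generates it freely over $Z$, and
also freely over $Z'$. Define $\tau$ by $z'\mathbf p=\tau(z')\mathbf p$. Since $Z$
and $Z'$ supercommute, $\tau$ is an anti-isomorphism, and $P$ is the module described
in the theorem. This proves the first formula. If $\dim E<\infty$, then
$E^*\otimes_ZK$ is a free resolution of the $Z'$-module $E^*\otimes_ZP=E^\vee$, which
gives the second.

(c) By Proposition~\ref{prop:L}, $L_0^{\rm tot}=[Q,o(\beta)]$, because
$o(\partial^2y)=0$ for $y$ of conformal weight $0$. In energy $0$ the operator
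$o(\beta)$ is again given by matrices over $Z\otimes Z'$. So the central element
$L_0+L'_0-a_\sigma$ is null-homotopic on $K$, and it kills $P$.
\end{proof}

\begin{theorem}\label{th:dual}
{\rm(a)} For every $Z$-module $E$ and every module $N'$ over $W'$ we have
$H^i(M(E),N')=0$ for $i<0$, and
\[
 H^0(M(E),N')_n\cong\Hom_{Z\otimes Z'}(P,E\otimes\Sing_nN').
\]

{\rm(b)} Let $E$ and $E'$ be finite-dimensional, and define the $Z$-module $E'^\vee$
by means of $\tau^{-1}$. Then
\[
 \Hom_W\bigl(M(E'^\vee),M(E)\bigr)_n\cong\Hom_{W'}\bigl(M'(E^\vee),M'(E')\bigr)_n ,
\]
where the subscript indicates homomorphisms that raise the energy by $n$.
\end{theorem}

\begin{proof}
(a) Filter the complex as in the previous proof, but place all of $N'$ in degree
$0$. Then $\gr Q=\sum_i\sum_{m>0}\pm J^i_{-m}c^i_m$. Its cohomology is
$E\otimes N'\otimes S(c^i_m:m\leq0)$, which has non-negative ghost numbers. This
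proves the vanishing. In particular, $H^0(M(E),-)$ is left exact.

Let $N'^{[s]}$ be the largest graded submodule of $N'$ concentrated in energies
$\geq s$. Its component of energy $s$ is $\Sing_sN'$. Let $s<s^+$ be consecutive
elements of the set consisting of $0$, $n$ and the energies of $N'$. The quotient
$N'^{[s]}/N'^{[s^+]}$ embeds in $M'^*(\Sing_sN')$, with the energy shifted by $s$.
If $s<n$, then Theorem~\ref{th:red}(a) and left exactness show that this quotient
has no $H^0$ in energy $n$. Hence
\[
 H^0(M(E),N'^{[s]})_n=H^0(M(E),N'^{[s^+]})_n .
\]
After finitely many steps we reach $N'^{[n]}$. For this module $n$ is the lowest
energy, and Theorem~\ref{th:red}(b) applies.

(b) The proof of (a) is symmetric in $W$ and $W'$. Computing $H^0(M(E),M'(E'))_n$
in the two ways, we obtain
\[
 \Hom_Z(E'^\vee,\Sing_nM(E))\cong\Hom_{Z'}(E^\vee,\Sing_nM'(E')).
\]
Now use the universal property of Verma modules.
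\end{proof}

\begin{remark}
Theorems~\ref{th:main}, \ref{th:red}(a,b) and \ref{th:dual} include the critical
level $k=k'=-h^\vee$. We do not know whether $q$ can always be chosen to be a
differential polynomial when the hypothesis of Theorem~\ref{th:main}(b) fails.
\end{remark}

\section{Examples}\label{sec:5}

\subsection{Critical $W$-strings}

Suppose that the simple quotient of $W'$ is $\CC$. The homomorphism $W'\to\CC$ kills
all $J'^i$. Applying it to $q$, we obtain a charge
\[
 \sum_i(-1)^{p(a_i)}J^ic^i+\dots\in(W\otimes\Gh(\fg^f))^\wedge .
\]

Let $\fg$ be a simply laced Lie algebra of rank $r$ and Coxeter number $h$, with long
roots of square length $2$, and let $f$ be principal. The simple $W$-algebra of level
$k'=-h+\frac h{h+1}$ is the trivial minimal model \cite{FKW,A}. The central charge of
$W$ is $r\bigl(1-h(h+1)(\kappa-1)^2/\kappa\bigr)$, where $\kappa=k+h$. Substituting
$\kappa=-\frac h{h+1}$, we get the following.

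\begin{corollary}
The principal $W$-algebra of a simply laced Lie algebra, at the level
$k=-h-\frac h{h+1}$, has a polynomial BRST charge. Its central charge at this level is
$c=r(4h^2+4h+2)$. In particular, the $W_N$ algebra has a BRST operator at
$c=(N-1)(4N^2+4N+2)$ for every $N\geq2$.
\end{corollary}

For $N=2,3,4$ these are the known values $26$, $100$ and $246$. In the untwisted
sector (\ref{eq:a}) gives the intercept $a_1=rh(h+1)/6$, which equals $1$ for the
Virasoro algebra and $4$ for $W_3$.

\subsection{Superconformal algebras}

Let $f$ be minimal and $(x|x)=\frac12$. By Theorem~\ref{th:main}(b), the charge is
polynomial for every $k$. The levels $k'$ at which the simple quotient is $\CC$ are
listed in \cite[Table 1]{KMP} for the unitary families (for $spo(2|m)$ with $m\leq2$,
take the trivial module at $c=0$). They give BRST operators for $W$ alone in the
following cases, cf.\ \cite{SSN,KS}:
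\[
\begin{array}{c|c|c|c}
 \fg & k' & k & c\\ \hline
 spo(2|m),\ m\neq3 & -1/2 & m-7/2 & m^2-12m+26\\
 ps\ell(2|2) & -1 & 1 & -12\\
 F(4) & -2/3 & 14/3 & -20\\
 G(3) & -3/4 & 15/4 & -23
\end{array}
\]
For $D(2,1;a)$ we have $k'=-k$, and Theorem~\ref{th:main} gives a BRST operator for
the product of two non-linear big $N=4$ algebras of opposite levels.

\subsection{The Ramond sector and the $N=2$ twisted sector}

For $\fg=spo(2|1)$, formula (\ref{eq:a}) gives $a_\sigma=\frac12$ in the
Neveu--Schwarz sector and $a_\sigma=\frac58$ in the Ramond sector. By \cite[Section 5.1]{KW2},
the Ramond determinant at energy $\frac12mn$ vanishes at
\[
 h_{n,m}(k)=\frac{(\frac n2-m\kappa)^2-(\kappa-\frac12)^2}{4\kappa}+\frac1{16},
 \qquad\kappa=k+\tfrac32 .
\]
Passing to $k'$ replaces $\kappa$ by $-\kappa$, and
$h_{n,m}(k)+h_{n,m}(k')+\frac12mn=\frac58$. This agrees with
Theorems~\ref{th:red}(c) and \ref{th:dual}(b).

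For $\fg=s\ell(2|1)$ and the outer involution $\sigma$, the generators of conformal
weights $1,\frac32,\frac32,2$ have $\nu_i=\frac12,0,\frac12,0$. Hence
$a_\sigma=\frac14$. The zeros of the determinant \cite[Section 5.3]{KW2} are
\[
 h_{n,m}(k)=\frac{(\frac n2-m\kappa)^2-\kappa^2}{4\kappa}+\frac18,\qquad\kappa=k+1,
\]
and again $h_{n,m}(k)+h_{n,m}(k')+\frac12mn=a_\sigma$.

\end{document}
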